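\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\br}{\mathbf{r}}
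\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{The Cartier Transform of the Global Nilpotent Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a curve of genus at least two in characteristic $p$, the inverse Cartier
transform turns each component of the global nilpotent cone of rank $r\leq p$
into a family of connections. Rescaling the connections degenerates this family
to a cycle on the nilpotent cone. We determine these cycles for every curve,
degree and component: the resulting operator acts on Eisenstein cycles by
replacing each spectral parameter with its $p$th roots. In particular, we count
the fibres of the Higgs--de Rham flow over very stable Hodge bundles, and we
count nilpotent opers according to the type of their $p$-curvature.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective curve of genus $g\geq 2$ over an algebraically
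closed field $k$ of characteristic $p$, with relative Frobenius $F:X\to X'$. Fix
a rank $r\leq p$ and a lifting of $X'$ to $W_2(k)$. The {\em global nilpotent
cone} $\Nil_{r,d}(X')$ is the reduced stack of nilpotent Higgs bundles of rank
$r$ and degree $d$. The inverse Cartier transform $C^{-1}$ of
Ogus--Vologodsky \cite{OV} identifies it with the reduced stack of connections
of degree $pd$ on $X$ with nilpotent $p$-curvature. One returns from a
connection $\nabla$ to a Higgs bundle by letting $\lambda\to 0$ in the
$\lambda$-connection $\lambda\nabla$ \cite{Simpson}. On semistable objects, the
composite of the two operations is one step of the {\em Higgs--de Rham flow}
\cite{LSZflow}. We consider the problem of computing this composite on cycles.

\subsection{Results}
Write $\Lambda_\alpha$ for the irreducible components of the nilpotent cones of
$X$ and $X'$. They all have dimension $r^2(g-1)$, and a {\em cycle} will be a
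possibly infinite linear combination of them. Given
$\Lambda_\alpha\subset\Nil_{r,d}(X')$, let $\cZ_\alpha$ be the closure of
$\Gm\cdot C^{-1}(\Lambda_\alpha)$ in the stack of $\lambda$-connections. Its
fibre at $\lambda=0$ consists of nilpotent Higgs bundles, because the
$p$-curvature of a $0$-connection $\theta$ is $\theta^p$. This fibre defines a
cycle
\[
\sF(\Lambda_\alpha)=\sum_\beta m_{\beta\alpha}\Lambda_\beta
\quad\text{on }\Nil_{r,pd}(X).
\]
We will see that each row of the matrix $(m_{\beta\alpha})$ has finitely many
nonzero entries, so that $\sF$ extends to all cycles.

We compute $\sF$ on cycles that come from Eisenstein series. For a composition
$\br=(r_1,\dots,r_l)$ of $r$ and $\be\in\Z^l$, let $Y_{\br,\be}$ be Laumon's
stack of vector bundles with a flag of subsheaves whose successive quotients
have ranks $r_a$ and degrees $e_a$. Its virtual conormal cycle is a cycle
$\sL_{\br,\be}$ on the nilpotent cone (Section \ref{sec:Laumon}). Put
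\[
\sE_{\br,e}(z_1,\dots,z_l)=\prod_{a<a'}\Big(1-\frac{z_{a'}}{z_a}\Big)^{(2-2g)r_a}
\sum_{e_1+\dots+e_l=e}\sL_{\br,\be}\,z^{\be},
\]
expanded in the ratios $z_{a+1}/z_a$, and write $\sE_{\br,e}^\alpha(z)$ for the
coefficient of $\Lambda_\alpha$. Let $\zeta=\exp(2\pi i/p)\in\C$. Our main
theorem is:

\begin{thm}\label{main}
\mbox{}
\begin{enumerate}
\item Each $\sE^\alpha_{\br,e}(z)$ is the expansion of an element of
$\mathbb{Q}[z_a^{\pm1},(z_a-z_{a'})^{-1}]$.
\item For every $\br$ and $d$,
\begin{equation}\label{main formula}
\sF\,\sE_{\br,d}(w_1^p,\dots,w_l^p)=(-1)^{(r-1)(p-1)d}\,p^{r(g-1)}
\sum_{(r_{aj})}\sE_{(r_{aj}),\,pd}\big((\zeta^jw_a)_{a,j}\big).
\end{equation}
The sum is over the $l\times p$ arrays of nonnegative integers with
$\sum_j r_{aj}=r_a$. An array is read lexicographically as a composition of $r$,
and its zero entries are omitted together with their variables.
\item The identities \eqref{main formula} determine every $m_{\beta\alpha}$. In
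particular, $\sF$ does not depend on the lifting of $X'$.
\end{enumerate}
\end{thm}

For $l=1$, the theorem gives the limit of the locus of connections with
vanishing $p$-curvature. For $l=r$ it says that, up to the displayed sign, $\sF$
sends the coefficient of $z^{\be}$ to $p^{rg}$ times the coefficient of
$z^{p\be}$. To extract an individual $m_{\beta\alpha}$, one inverts a finite
unitriangular matrix of multiplicities of Laumon cycles. That matrix does not
involve Frobenius; we do not give a closed form for its inverse.

The entries have an enumerative meaning. Let $P$ be a stable Hodge bundle, that
is, a stable Higgs bundle fixed by $\Gm$. It is {\em very stable} \cite{HH} if
no other nilpotent Higgs bundle $(E,\theta)$ has
$\lim_{t\to0}(E,t\theta)=P$. Let $W_P$ be the space of connections with
$\lim_{\lambda\to0}(E,\lambda\nabla)=P$.

\begin{thm}\label{counts}
Let $P$ be a very stable Hodge bundle of degree $pd$ that lies on a single
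component $\Lambda_\beta$. Then $C^{-1}(\Lambda_\alpha)\cap W_P$ is finite, and
the intersection number is $m_{\beta\alpha}$.
\end{thm}

Thus $m_{\beta\alpha}$ counts the points of $\Lambda_\alpha$ that the flow sends
to $P$. When $P=(E,0)$ with $E$ general, it is the degree of the forgetful map
$C^{-1}(\Lambda_\alpha)\to\Bun_{r,pd}$. The corresponding coefficients on the
right of \eqref{main formula} are generating series of Euler characteristics of
spaces of flags of subbundles (Lemma \ref{Eisenstein function}).

At the other extreme, take $d=0$ and let the Higgs field of $P$ be regular at
every point of $X$. Then $W_P$ is the space of $GL_r$-opers with associated
graded $P$. Let $n_\alpha$ be the number of these opers on
$C^{-1}(\Lambda_\alpha)$, counted with intersection multiplicity.

\begin{corollary}\label{opers}
For every composition $\br$ of $r$,
\[
\sum_\alpha n_\alpha\,\sE^\alpha_{\br,0}(z)=
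p^{r(g-1)}\sum_S\ \prod_{x\neq x'\in S}(1-x/x')^{1-g},
\]
where $S$ runs over the sets consisting of $r_a$ distinct $p$th roots of $z_a$
for each $a$. These identities determine all the $n_\alpha$.
\end{corollary}

Particular entries of $\sF$ have been studied at length. When $\Lambda_\alpha$
is the zero section, $n_\alpha$ counts dormant opers. The case $l=1$ of
Corollary \ref{opers} is, up to a factor $p^g$ from the centre, the formula
conjectured by Joshi and proved for large $p$ by Wakabayashi \cite{Wak}.
Mochizuki \cite{Mochizuki} counted nilpotent opers of each type in rank two, and
Joshi--Pauly \cite{JP} proved finiteness in higher rank. The entry indexed by
the two zero sections is the degree of the generalized Verschiebung. For rank
two and a general curve, it is computed in \cite{LP,Osserman} when $g=2$ and in
\cite{KW,Zhang} for all $g$. The other rank two components
$C^{-1}(\Lambda_\alpha)$ are studied in \cite{PP}. Theorem \ref{main} concerns
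the whole matrix, in all ranks $r\leq p$, including the components that contain
no very stable or even semistable point.

\subsection{Method of Proof}
Frobenius acts in an evident way on tautological classes, as was observed and
exploited in \cite{dCMSZ}. Markman's method \cite{Markman} expresses the
diagonal, in the product of a moduli space with a compactification, as a Chern
class. Applied to parabolic Higgs bundles \cite{LL}, it shows that tautological
integrals determine a cycle on the stable nilpotent cone. Every component
acquires stable points once flags are added at enough points of $X$. So it
suffices to compare the tautological integrals of the two sides of
\eqref{main formula}.

We make the comparison in characteristic zero, where Eisenstein cycles are
characteristic cycles of constructible functions, and we let the parabolic
weights vary. By induction on the rank, the two sides jump by the same amount
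across every wall. Their difference is therefore constant, and its symmetry
under the affine Weyl group forces it to vanish. This combination of
wall-crossing and Hecke symmetry is borrowed from the proof of the parabolic
Verlinde formula by Szenes--Trapeznikova \cite{ST}.

\subsection{Notation}\label{sec:notation}
We write $\omega$ for the canonical bundle of a curve. We may assume that $k$ is
countable. We lift $X$ and $X'$, with any marked points, to $W(k)$, and embed
$W(k)$ in $\C$. Cohomology has coefficients in
$\overline{\mathbb{Q}}_\ell\cong\C$, and we identify the homology of each curve
with that of its complex lift. In particular,
$F_*:H_*(X)\to H_*(X')$ makes sense for the complex curves.

\section{The Nilpotent Cone and Eisenstein Cycles}
The material of this section is essentially known
\cite{Laumon1,Laumon2,Bozec,SS}. We include arguments that work in every
characteristic.

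\subsection{Components}
The {\em type} of a nilpotent Higgs bundle $(E,\theta)$ is the list
$\alpha=(\br,\be)$ of the ranks and degrees of the nonzero bundles
$\ker\theta^a/\ker\theta^{a-1}$.

\begin{lemma}\label{components}
The Higgs bundles of type $\alpha$, if there are any, form a smooth irreducible
stack $\Lambda_\alpha^\circ$ of dimension $r^2(g-1)$. Their closures
$\Lambda_\alpha$ are the components of the nilpotent cone.
\end{lemma}
\begin{proof}
Define $\Lambda_\alpha^\circ$ as the stack of Higgs bundles with a flag of
subbundles $G_\bullet$ of type $\alpha$, such that
$\theta G_a\subset G_{a-1}\otimes\omega$ and the maps
$\operatorname{gr}_{a+1}\to\operatorname{gr}_a\otimes\omega$ are injective for
each member of the family. Then $G_a=\ker\theta^a$, so forgetting the flag is a
monomorphism.

The deformation complex is
$\operatorname{ad}\theta:\mathfrak p\to\mathfrak n\otimes\omega$, where
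$\mathfrak p$ and $\mathfrak n$ consist of the endomorphisms that preserve,
respectively lower, the flag. At the generic point of the curve, the centralizer
of $\theta$ has dimension $\sum r_a^2=\rk\mathfrak p-\rk\mathfrak n$. Hence the
cokernel of $\operatorname{ad}\theta$ is torsion and $\mathbb H^2=0$. The stack
is therefore smooth of dimension
$\chi(\mathfrak n\otimes\omega)-\chi(\mathfrak p)=r^2(g-1)$.

Every point degenerates to its associated graded. The graded objects are chains
of injections of bundles, so they form an open substack of the irreducible stack
of flags of coherent sheaves of a fixed numerical type. Thus
$\Lambda^\circ_\alpha$ is connected.
\end{proof}

\subsection{Laumon Cycles}\label{sec:Laumon}
The stack $Y=Y_{\br,\be}$ of flags $0=G_0\subset\dots\subset G_l=E$ is smooth,
and $\pi:Y\to\Bun$ is representable and proper. For a smooth chart $V\to\Bun$,
put $Y_V=Y\times_{\Bun}V$. The codifferential $d\pi$ is a section of the
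pullback of $T^*Y_V$ to $Y_V\times_VT^*V$. We push its localized top Chern class
forward to $T^*V$ and multiply by $(-1)^{\dim Y-\dim\Bun}$.

A zero of $d\pi$ is a Higgs field $\theta$ that annihilates the tangent space of
$Y$, hence the image of each $\Ext^1(E/G_{a-1},G_a)$ in $\Ext^1(E,E)$. By Serre
duality,
\begin{equation}\label{lowering}
\theta G_a\subset G_{a-1}\otimes\omega .
\end{equation}
So $\theta$ is nilpotent, and our class is a top-dimensional cycle on the
pullback of the nilpotent cone to $V$. These cycles descend to a cycle
$\sL_{\br,\be}$. The construction commutes with specialization over $W(k)$
\cite[Section 20.3]{Fulton}.

\begin{lemma}\label{basis}
Let $U\subset\Bun_{r,e}$ be a quasi-compact open substack. The cycles
$\sL_\alpha$, for the finitely many types $\alpha$ such that $\Lambda_\alpha$
meets $T^*U$, restrict to a basis of the group of cycles over $U$.
\end{lemma}
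\begin{proof}
Write $\beta\geq\alpha$ if, for every $a$, the pair
$(\rk,\deg)$ of $\ker\theta^a$ is lexicographically at least as large for
$\beta$ as for $\alpha$. By \eqref{lowering} we have $G_a\subset\ker\theta^a$,
so $\sL_\alpha$ involves only $\Lambda_\beta$ with $\beta\geq\alpha$. Over the
generic point of $\Lambda_\alpha$ we must have $G_a=\ker\theta^a$, and there the
zero scheme of $d\pi$ is $\Lambda_\alpha^\circ$. By Lemma \ref{components}, the
coefficient of $\Lambda_\alpha$ is $(-1)^{\dim Y-\dim\Bun}$.
\end{proof}

For later use we record that
\begin{equation}\label{reldim}
\dim Y-\dim\Bun=\sum_{a<a'}\big(r_ar_{a'}(1-g)+r_ae_{a'}-r_{a'}e_a\big).
\end{equation}

\subsection{Characteristic Cycles}
A constructible function $f$ on a smooth complex variety $V$ has a
characteristic cycle $\CC(f)$ in $T^*V$ \cite[Chapter IX]{KS}, \cite{Kennedy}.
We normalize it so that $\CC(1)$ is the zero section. It is additive and
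commutes with smooth pullback and external products, so it is defined on smooth
stacks. For a proper map $\pi:Y\to V$ of smooth varieties, let $\pi_*$ denote
integration along the fibres with respect to Euler characteristic. Then
\begin{equation}\label{pushforward}
\CC(\pi_*f)=(-1)^{\dim Y-\dim V}\operatorname{pr}_*(d\pi)^!\CC(f),
\end{equation}
where $\operatorname{pr}:Y\times_VT^*V\to T^*V$ is the projection.

\begin{lemma}\label{Eisenstein function}
Over $\C$, let $f_{\br,\be}(E)$ be the Euler characteristic of the space of
flags of {\em subbundles} of $E$ of type $(\br,\be)$. Then
$\sE_{\br,e}=\sum_{\be}\CC(f_{\br,\be})z^{\be}$. The coefficient of the zero
section, over $\C$ and over $k$, is $\sum_{\be}f_{\br,\be}(E)z^{\be}$ for a very
general bundle $E$ on the complex curve.
\end{lemma}
\begin{proof}
By \eqref{pushforward}, $\sL_{\br,\be}=\CC(\pi_*1)$. Fix a flag of subbundles,
and consider the flags of subsheaves that saturate to it and differ from it only
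at a given point. Split the flag near that point and count the fixed points of
the diagonal torus. A basis vector that enters at step $a$ has vanishing orders
$d_a\geq\dots\geq d_{l-1}\geq0$, so the generating series is
$\prod_{a<a'}(1-z_{a'}/z_a)^{-r_a}$. Allowing all points of the curve raises
this series to the power $2-2g$. This proves the first assertion.

The coefficient of the zero section in $\CC(f)$ is the generic value of $f$.
Every other component is a cone with positive-dimensional fibres, so it lies
over a proper closed substack of $\Bun$. The same then holds for its
specialization to $k$.
\end{proof}

\section{Parabolic Bundles and their Moduli}
\subsection{Weights and Stability}
Fix $n\geq2$ distinct points $x_1,\dots,x_n$ of the curve, with sum $D$. Let
$\Omega=\Omega_1\sqcup\dots\sqcup\Omega_n$, where each $\Omega_\nu$ is an
ordered set of $r$ labels. The {\em root hyperplanes} in $\mathbb R^\Omega$ are
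given by $b_i-b_j\in\Z$, with $i\neq j$ in the same $\Omega_\nu$.

For $b$ on no root hyperplane and $e\in\Z$, let $\cB_{b,e}$ be the stack of
increasing families $(E_t)_{t\in\mathbb R}$ of rank $r$ bundles such that
\[
E_{t+1}=E_t(D),\qquad \deg E_t=e+\sum_{i\in\Omega}\lfloor t+b_i\rfloor,
\]
and $E_t$ jumps by a line $L_i$ at $x_\nu$ whenever $t+b_i\in\Z$ with
$i\in\Omega_\nu$. This stack is locally constant in $b$. If
$b\in(0,1)^\Omega$, it is the stack of bundles $E_0$ of degree $e$ with a full
flag at each $x_\nu$; smaller subspaces carry larger weights. The cotangent
stack $T^*\cB_{b,e}$ parameterizes Higgs fields with simple poles along $D$
whose residues lower the flags.

Call $I\subset\Omega$ {\em balanced} if the sets $I_\nu=I\cap\Omega_\nu$ all
have the same size. A subbundle or subquotient of rank $r'$ is an object of
$\cB_{b|_I,e'}$ for some balanced $I$ and some $e'$. Its {\em slope} is
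$(e'+\sum_{i\in I}b_i)/r'$, and this defines $b$-stability. The {\em wall}
$(I,e')$, for $0<r'<r$, is the hyperplane on which this slope equals that of
$(\Omega,e)$. A wall determines $(I,e')$ up to replacing it by the complementary
pair. Its equation involves all $nr\geq 4$ coordinates, so it is not a root
hyperplane. We call $b$ {\em generic} if it lies on no wall and no root
hyperplane.

For generic $b$, let $M_{b,e}$ be the moduli space of stable points of
$T^*\cB_{b,e}$ \cite{Yokogawa}. Over $\C$ it is smooth and quasi-projective.
Its nilpotent cone is projective of half the dimension, and the inclusion of the
nilpotent cone is a homotopy equivalence.

\subsection{Tautological Classes}
The class $[E_t]-\sum_i\lfloor t+b_i\rfloor[L_i]$ on the product of $\cB_{b,e}$
with the curve does not depend on $t$; here $L_i$ is regarded as a sheaf
supported at its marked point. Let $\ch_q(\gamma)$ be the slant product of its
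$q$th Chern character with a homology class $\gamma$ of the curve, and let
$\xi_i=c_1(L_i)$.

Let $\sA_{\Omega,e}$ be the free graded-commutative algebra on the symbols
$\xi_i$ and the symbols $\ch_q(\gamma)$ of positive degree, linear in $\gamma$.
We set $\ch_0(\mathrm{pt})=r$ and $\ch_1([X])=e$. This algebra maps to
$H^*(\cB_{b,e})$ for every $b$. Let $\sA^0_{\Omega,e}$ be the kernel of the
derivation $\xi_i\mapsto1$, $\ch_q\mapsto\ch_{q-1}$. Its elements are unchanged
when the universal bundle is twisted by a line bundle from the base, so they
define classes on $M_{b,e}$. We have $\sA=\sA^0[\xi_i]$ for any $i$.

\begin{thm}[{\cite[Corollary 1.3 and the paragraphs following it]{LL}}]
\label{generation}
Over $\C$, and for generic $b$, the map $\sA^0_{\Omega,e}\to H^*(M_{b,e})$ is
surjective.
\end{thm}

In \cite{LL} the rank and degree are coprime; since the flags are full, a Hecke
modification arranges this. The components of the nilpotent cone are linearly
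independent in $H_*(M_{b,e})$. Hence a combination of them on which all of
$\sA^0$ integrates to zero is itself zero.

We use four operations on $\sA^0$. In the first two, $i\neq j$ lie in
$\Omega_1$.
\begin{enumerate}
\item The involution $s$ exchanges $\xi_i$ and $\xi_j$.
\item The automorphism $\st$ sends $\ch_q([X])$ to
$\ch_q([X])-(\xi_i^{q-1}-\xi_j^{q-1})/(q-1)!$ and fixes the other generators.
The operator $\st-1$ is locally nilpotent.
\item Let $\Omega=I\sqcup J$ with $I,J$ balanced and nonempty, and let
$e=e'+e''$. Additivity of $\ch$ gives a map
$\sA^0_{\Omega,e}\to(\sA^0_{I,e'}\otimes\sA^0_{J,e''})[u]$, where
$u=\xi_{i_0}-\xi_{j_0}$ for fixed $i_0\in I_1$, $j_0\in J_1$. Let
$R_{I,e'}(\eta)\in\sA^0_{I,e'}\otimes\sA^0_{J,e''}$ be the coefficient of
$u^{-1}$ in the expansion at $u=\infty$ of
\[
\eta\Big/\prod_{i\in I_1,\ j\in J_1}(\xi_i-\xi_j)^{2g-2+n}.
\]
\item The homomorphism $\psi:\sA^0_{\Omega,pd}(X)\to\sA^0_{\Omega,d}(X')$ fixes
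the $\xi_i$ and sends $\ch_q(\gamma)$ to $\ch_q(F_*\gamma)$.
\end{enumerate}
Since $F_*[X]=p[X']$, we have
\begin{equation}\label{psi commutes}
\st\psi=\psi\st^p,\qquad R_{I,d'}\psi=(\psi\otimes\psi)R_{I,pd'}.
\end{equation}

\begin{lemma}\label{uniqueness}
A linear functional $\Theta$ on $\sA^0$ with $\Theta\st^p=\Theta$ and
$\Theta s=-\Theta$ is zero.
\end{lemma}
\begin{proof}
Put $\delta=\xi_i-\xi_j$. Then $\st=\exp(\delta\partial)$ for a locally
nilpotent derivation $\partial$ of $\sA^0$ with $\partial\delta=0$. The element
$e\xi_i-\ch_2([X])$ lies in $\sA^0$ and has derivative $1$, so $\partial$ is
surjective. Hence $\st^p-1$ has image $\delta\sA^0$, and $\Theta$ vanishes on
this ideal. Finally, $2\Theta(\eta)=\Theta(\eta-s\eta)$ and
$\eta-s\eta\in\delta\sA^0$.
\end{proof}

\subsection{Adding Flags}
In this subsection the characteristic is arbitrary.

\begin{lemma}\label{many flags}
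Given a bundle $E$, for all large $n$ there is a generic $b\in(0,1)^\Omega$ such
that $E$ with general flags is $b$-stable.
\end{lemma}
\begin{proof}
Start with the weights $(i-\frac12)/r$, $1\leq i\leq r$, at each point. Let
$G\subset E$ be a subbundle of rank $r'$ and degree $-h$, whose fibre at $x_\nu$
lies in a Schubert cell of codimension $c_\nu$. Then $r'$ times the difference
of the slopes of $G$ and $E$ is
\[
-h-\frac{r'\deg E}{r}+\frac1r\sum_\nu c_\nu-\frac{n\,r'(r-r')}{2r}.
\]
For fixed $n$, only finitely many values of $h$ can make this nonnegative. The
bundle $G^\vee\otimes E/G$ is a quotient of $E^\vee\otimes E$, so a fixed twist
of it is globally generated. It follows that the scheme of such subbundles has
dimension at most $rh+c$, where $c$ depends only on $E$. For general flags, a
dimension count gives $\sum c_\nu\leq rh+c$. The displayed quantity is then
negative for large $n$, and it remains so after a small perturbation of $b$.
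\end{proof}

By a {\em flagged} $\lambda$-connection we mean a $\lambda$-connection without
poles, together with arbitrary full flags at the $x_\nu$. For generic
$b\in(0,1)^\Omega$ the stable ones form a bounded family. We use Langton's
theorem \cite{Langton} in the following form; see \cite{Yokogawa} for parabolic
structures and \cite{Langer} for $\lambda$-connections.

\begin{prop}\label{Langton}
A flagged $\lambda$-connection over a discrete valuation ring, with stable
generic fibre, can be modified along the special fibre so that this fibre is
stable too. The result is unique up to isomorphism.
\end{prop}

The usual proof applies unchanged. One repeatedly replaces the family by the
kernel of its map to the minimal-slope quotient of the special fibre. An infinite
sequence of such steps would produce a destabilizing quotient over the
completion.

It follows that the space of stable flagged nilpotent Higgs bundles is proper
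over $W(k)$. Indeed, if $\theta$ is nilpotent over the fraction field and $E$ is
any extension of the bundle, then the reflexive hull of
$\sum_a\theta^a(E\otimes\omega^{-a})$ is an extension preserved by $\theta$. The
flags extend, and Proposition \ref{Langton} applies.

\section{Analysis of Eisenstein Integrals}
In this section the base field is $\C$.

\subsection{The Integrals}
For $\sigma:\Omega\to\{1,\dots,l\}$ and $\be\in\Z^l$ with sum $e$, define a
function $f_b^{\sigma,\be}$ on $\cB_{b,e}$. Its value at $E$ is the Euler
characteristic of the space of flags of subbundles of $E$ whose $a$th
subquotient has type $(\sigma^{-1}(a),e_a)$. Zero subquotients are allowed. The
function vanishes unless all fibres of $\sigma$ are balanced.

\begin{lemma}\label{admissible}
On any quasi-compact open substack, $f_b^{\sigma,\be}$ is a finite integral
combination of functions $\pi_*1$, where $\pi:Y\to\cB_{b,e}$ is a stack of flags
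of parabolic subsheaves of fixed numerical type. Each such $Y$ is smooth, $\pi$
is proper, and all zeros of $d\pi$ are nilpotent Higgs fields.
\end{lemma}
\begin{proof}
View parabolic bundles as bundles on a root stack of the curve. Coherent sheaves
on the root stack have no $\Ext^2$, so $Y$ is smooth. The map $\pi$ is a
relative flag Quot scheme, and \eqref{lowering} holds with the same proof.

For a coherent sheaf $Q$, consider the chains
$0\subsetneq Q_1\subsetneq\dots\subsetneq Q_h\subseteq Q$ of torsion subsheaves,
$h\geq0$. The sum over $h$ of $(-1)^h$ times the Euler characteristic of the
space of chains is $1$ if $Q$ is locally free. Otherwise it is $0$, as one sees
by adding or removing the maximal torsion subsheaf. Apply this to each
subquotient of a flag of subsheaves. Only finitely many numerical types occur,
because the degrees of subsheaves in a bounded family are bounded above.
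\end{proof}

Thus, for generic $b$, the cycle $\CC(f_b^{\sigma,\be})$ restricts to a compact
cycle on $M_{b,e}$. Integrals over characteristic cycles will always mean
integrals over this restriction. Put
\[
\epsilon(b,e)=(-1)^{(r-1)e+\sum_\nu\sum_{i<j\in\Omega_\nu}\lfloor b_i-b_j\rfloor},
\qquad
\Phi^\sigma_{b,e}(\eta)=\epsilon(b,e)\sum_{\be}z^{\be}
\int_{\CC(f_b^{\sigma,\be})}\eta
\]
for $\eta\in\sA^0$. Since the degrees of subbundles are bounded above, this
series lies in the domain
$\C[[z_2/z_1,\dots,z_l/z_{l-1}]][z_1^{\pm1},\dots,z_l^{\pm1}]$.

Let $i\neq j\in\Omega_1$, let $s$ also denote their transposition, and let
$v\in\Z^\Omega$ have entries $1$ at $i$, $-1$ at $j$ and $0$ elsewhere. Then
\begin{equation}\label{symmetries}
\Phi^{\sigma s}_{sb,e}(s\eta)=-\Phi^\sigma_{b,e}(\eta),\qquad
\Phi^\sigma_{b+v,e}(\eta)=\frac{z_{\sigma(j)}}{z_{\sigma(i)}}\,
\Phi^\sigma_{b,e}(\st\eta).
\end{equation}
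The first identity is a relabelling, together with
$\epsilon(sb,e)=-\epsilon(b,e)$. For the second, translation by $v$ does not
change the stack, the stability condition or $\epsilon$. It changes the
tautological classes by $\st$, lowers $e_{\sigma(i)}$ by one, and raises
$e_{\sigma(j)}$ by one.

\subsection{Crossing a Root Hyperplane}
Let $b_0$ lie on exactly one hyperplane among the walls and root hyperplanes,
and let $b_\pm$ be nearby generic points on its two sides.

\begin{prop}\label{root crossing}
If $b_0$ lies on a root hyperplane, then
$\Phi^\sigma_{b_+,e}=\Phi^\sigma_{b_-,e}$.
\end{prop}
\begin{proof}
At $b_0$, two lines $L_i,L_j$ merge into a two-dimensional jump $U$. Let
$\overline\cB$ be the corresponding stack of parabolic bundles. Both
$\cB_{b_\pm,e}$ are the $\mathbb P^1$-bundle $\rho:\cB\to\overline\cB$ of lines
in $U$; the two sides differ in which of $i,j$ labels the subspace. Since $b_0$
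is on no wall, stability for $b_\pm$ agrees with stability for $b_0$.

Write $f_\pm=f^{\sigma,\be}_{b_\pm}$. We claim that
\begin{equation}\label{Hecke relation}
f_-=\rho^*\rho_*f_+-f_+ .
\end{equation}
It suffices to check the contribution of a single flag of subbundles, on a fibre
of $\rho$. If one subquotient of the flag receives all of $U$, the flag
contributes the same constant to $f_+$ and $f_-$. Otherwise it singles out a
point of $\mathbb P(U)$. Its contributions to $f_+$ and $f_-$ are then either
both zero, or the characteristic functions of this point and of its complement,
in some order. In all cases \eqref{Hecke relation} holds.

Let $\delta=c_1(T_\rho)$. The classes defined by $\eta$ on the two sides differ
by exchanging the Chern roots of $U$. They therefore have the form
$\eta_\pm=\eta_0\pm\delta\eta_1$, with $\eta_0,\eta_1$ pulled back from
$\overline\cB$. Now $\cB\times_{\overline\cB}T^*\overline\cB$ is the zero locus
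in $T^*\cB$ of a section of $T_\rho^\vee$, and its stable part is a
$\mathbb P^1$-bundle over the stable part of $T^*\overline\cB$. Smooth pullback
and \eqref{pushforward} give
\[
\int_{\CC(\rho^*\rho_*f_+)}\eta_-=-2\int_{\CC(\rho_*f_+)}\eta_1
=-2\int_{\CC(f_+)}\delta\eta_1 .
\]
By \eqref{Hecke relation},
$\int_{\CC(f_-)}\eta_-=-\int_{\CC(f_+)}\eta_+$. The sign $\epsilon$ also changes
across the hyperplane.
\end{proof}

\subsection{Crossing a Wall}
Now let $b_0$ lie on the wall $(I,e')$, with complementary pair $(J,e'')$. We
may take $b_0$ rational. Let $b_+$ be the side on which $(I,e')$ has the smaller
slope. The weights $b_0|_I$ and $b_0|_J$ are generic, since otherwise $b_0$
would lie on a second wall. The localization in the next proof is a form of the
Lagrangian residue of \cite{MO}.

\begin{prop}\label{wall crossing}
There is a sign $\epsilon_I$, depending only on $I\subset\Omega$ and $g$, such
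that
\[
\Phi^\sigma_{b_+,e}(\eta)-\Phi^\sigma_{b_-,e}(\eta)=\epsilon_I\,
\big(\Phi^{\sigma|_I}_{b_0|_I,e'}\otimes\Phi^{\sigma|_J}_{b_0|_J,e''}\big)
\big(R_{I,e'}\eta\big).
\]
\end{prop}
\begin{proof}
Write $\cB,\cB',\cB''$ for the three stacks of parabolic bundles, and $M',M''$
for the two Higgs moduli spaces of smaller rank.

{\em Step 1.} Let $\cT$ parameterize $b_0$-semistable Higgs bundles with
trivializations of $L_{i_0}$ and $L_{j_0}$. A strictly semistable Higgs bundle
has two stable factors $E'\in M'$ and $E''\in M''$. Its automorphism group is
$\Gm^2$ if it splits and $\Gm$ otherwise. So $\cT$ has trivial stabilizers, and
it is affine over the moduli space of semistable Higgs bundles. Let $\Gm$ rescale
the first trivialization. The fixed locus is
$\iota:M'\times M''\hookrightarrow\cT$, and the two GIT quotients are
$M_{b_\pm,e}$.

The nilpotent locus $\cT^{\mathrm{nil}}$ has projective quotient. Suppose an
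invariant cycle on $\cT^{\mathrm{nil}}$ equals $\iota_*\kappa$ in localized
equivariant homology. Apply the localization formula on the projective scheme
$(\cT^{\mathrm{nil}}\times\mathbb P^1)/\!\!/\Gm$ \cite{Thaddeus,EG}. Its fixed
loci are the nilpotent cones of $M_{b_+,e}$, $M_{b_-,e}$ and $M'\times M''$. We
find that the integrals of $\eta$ over the two quotients of the cycle differ by
the coefficient of $u^{-1}$ in $\int_\kappa\eta$, up to a universal sign.

{\em Step 2.} We claim that, for the cycle $\CC(f)$ with
$f=f^{\sigma,\be}_{b_0}$,
\begin{equation}\label{localized class}
\kappa=\frac{\CC(f|_{\cB'\times\cB''})}{\eu(N)},\qquad
N=-\RHom(E'',E')-\RHom(E',E''),
\end{equation}
where $\eu$ is the equivariant Euler class. By Lemma \ref{admissible} it
suffices to treat $f=\pi_*1$. The zero locus of $d\pi$, pulled back to $\cT$, is
projective over $\cT^{\mathrm{nil}}$. It is the kernel of a linear map over the
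smooth stack $Y$, so it has a perfect obstruction theory. Up to trivial summands
its virtual tangent class is
\[
T_Y-T_\pi^\vee=T_\cB+T_\pi-T_\pi^\vee .
\]
By \eqref{pushforward}, its virtual class pushes forward to
$(-1)^{\rk T_\pi}\CC(f)$.

We apply virtual localization \cite{GP}. A fixed point is a split flag in
$E'\oplus E''$. The fixed locus, with the fixed part of the obstruction theory,
is thus the disjoint union of the products of the analogous zero loci for
$\pi':Y'\to\cB'$ and $\pi'':Y''\to\cB''$, over all splittings of the numerical
type. The virtual normal bundle is
$N+T_\pi^{\mathrm{mov}}-(T_\pi^{\mathrm{mov}})^\vee$, with Euler class
$(-1)^{\rk T_\pi^{\mathrm{mov}}}\eu(N)$. Hence
\[
\kappa=\sum\CC(\pi'_*1)\times\CC(\pi''_*1)/\eu(N).
\]
A variety with a $\Gm$-action has the Euler characteristic of its fixed locus,
so $\sum\pi'_*1\boxtimes\pi''_*1$ is the restriction of $f$. This proves
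\eqref{localized class}. For the same reason,
\[
f_{b_0}^{\sigma,\be}|_{\cB'\times\cB''}=\sum_{\be'+\be''=\be}
f_{b_0|_I}^{\sigma|_I,\be'}\boxtimes f_{b_0|_J}^{\sigma|_J,\be''}.
\]

{\em Step 3.} By parabolic Serre duality, the dual of $-\RHom(E',E'')$ is
$\RHom(E'',E'\otimes\omega(D))$ in $K$-theory. By Riemann--Roch, the difference
$\RHom(E'',E'\otimes\omega(D))-\RHom(E'',E')$ has Chern character
$(2g-2+n)\sum_{i\in I_1,j\in J_1}\exp(\xi_i-\xi_j)$. Therefore
\[
\eu(N)=(-1)^{\chi(E',E'')}\prod_{i\in I_1,\ j\in J_1}(\xi_i-\xi_j)^{2g-2+n}.
\]
Writing $b=b_0$, and $r',r''$ for the two ranks, we have
\[
\chi(E',E'')=r'r''(1-g)+r'e''-r''e'
+\sum_\nu\sum_{i\in I_\nu,\ j\in J_\nu}\lfloor b_j-b_i\rfloor .
\]
Since $\lfloor x\rfloor+\lfloor -x\rfloor=-1$ for $x\notin\Z$, the sign
$(-1)^{\chi(E',E'')}\epsilon(b,e)\epsilon(b|_I,e')\epsilon(b|_J,e'')$ depends
only on $I$ and $g$. Combining the three steps gives the formula.
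\end{proof}

\subsection{Rationality}
Let $\mathcal R=\C[z_a^{\pm1},(z_a-z_{a'})^{-1}]$.

\begin{prop}\label{rational}
Each $\Phi^\sigma_{b,e}(\eta)$ is the expansion of an element of $\mathcal R$.
\end{prop}
\begin{proof}
We use induction on $r$, and may assume that the fibres of $\sigma$ are
balanced. If $\sigma$ is constant, the series is a multiple of a monomial.
Otherwise choose $i,j\in\Omega_1$ with $\sigma(i)\neq\sigma(j)$, and put
$y=z_{\sigma(j)}/z_{\sigma(i)}$. Join $b$ to $b+v$ by a path that crosses
finitely many hyperplanes, one at a time. Propositions \ref{root crossing} and
\ref{wall crossing}, the inductive hypothesis and \eqref{symmetries} give
\[
(y-1)\Phi^\sigma_{b,e}(\eta)+y\,\Phi^\sigma_{b,e}\big((\st-1)\eta\big)
\in\mathcal R
\]
for all $\eta$. Now $y-1$ is a unit of $\mathcal R$ and $\st-1$ is locally
nilpotent. The assertion follows by induction on the least $h$ with
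$(\st-1)^h\eta=0$.
\end{proof}

\section{The Action of Frobenius}
\subsection{Comparison of Integrals}
Write $\Phi$ and $\Phi'$ for the series attached to the complex lifts of $X$ and
$X'$. The marked points of $X'$ are the $F(x_\nu)$.

\begin{prop}\label{comparison}
Let $b$ be generic and $\tau:\Omega\to\{1,\dots,l\}$. For all
$\eta\in\sA^0_{\Omega,e}$,
\begin{equation}\label{comparison formula}
\Phi'^{\,\tau}_{b/p,\,e/p}(\psi\eta)\Big|_{z_a=w_a^p}
=p^{r(g-1)}\sum_\sigma\Phi^\sigma_{b,e}(\eta)\Big|_{z_{aj}=\zeta^jw_a}.
\end{equation}
Here $\sigma$ runs over the lifts of $\tau$ to the lexicographically ordered set
$\{1,\dots,l\}\times\{1,\dots,p\}$, and the left side is defined to be zero if
$p\nmid e$.
\end{prop}
\begin{proof}
By Proposition \ref{rational}, both sides are well-defined rational functions of
$w$. Both vanish unless the fibres of $\tau$ are balanced, so assume that they
are. We use induction on $r$.

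If $r=1$, then $\tau$ has a constant value $a$, and only constant $\sigma$
contribute. The right side is
\[
p^{g-1}\sum_{j=1}^p\zeta^{je}w_a^e\int_{\operatorname{Pic}^e(X)}\eta .
\]
This vanishes if $p\nmid e$. If $p\mid e$ it equals the left side, because
$F^*:\operatorname{Pic}^{e/p}(X')\to\operatorname{Pic}^e(X)$ has degree $p^g$
over $k$, and the integrals are unchanged by specialization.

Let $r\geq2$, and let $\Theta_b(\eta)$ be the difference of the two sides. We
first show that it is independent of $b$. If $b/p$ lies on a root hyperplane or
a wall, then so does $b$. Neither side changes across a root hyperplane, by
Proposition \ref{root crossing}. Suppose $b$ crosses the wall $(I,e')$. If $p$
divides both $e'$ and $e''$, then $b/p$ crosses the wall $(I,e'/p)$ in the same
direction. The two jumps agree by Proposition \ref{wall crossing},
\eqref{psi commutes} and the inductive hypothesis, since a lift of $\tau$ is a
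pair of lifts of $\tau|_I$ and $\tau|_J$. Otherwise the left side does not jump,
and by the inductive hypothesis one factor in the jump of the right side is
zero.

So $\Theta_b=\Theta$ does not depend on $b$. Compare $b$ with $b+pv$. By
\eqref{symmetries} and \eqref{psi commutes},
\[
\Theta(\eta)=(w_{\tau(j)}/w_{\tau(i)})^p\,\Theta(\st^p\eta)
\qquad\text{for all } i\neq j\in\Omega_1 .
\]
If $\tau$ is not constant, choose $i,j$ with $\tau(i)\neq\tau(j)$. Then
$\Theta=0$, because $\st^p-1$ is locally nilpotent. If $\tau$ is constant, then
$\Theta\st^p=\Theta$, and the first identity of \eqref{symmetries} gives
$\Theta s=-\Theta$. In this case $\Theta=0$ by Lemma \ref{uniqueness}.
\end{proof}

\subsection{Integrals over the Limit Cycles}
We return to the field $k$. Fix a generic $b\in(0,1)^\Omega$. Given a cycle $Z$
on a nilpotent cone, pull it back to the stack of flagged Higgs bundles and
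restrict it to the $b$-stable locus. We denote the resulting proper cycle on
$M_{b,e}$ by $Z_b$. Only finitely many components $\Lambda$ have
$\Lambda_b\neq0$.

\begin{lemma}\label{detection}
If $\int_{Z_b}\eta=0$ for all $\eta\in\sA^0$, then $Z_b=0$.
\end{lemma}
\begin{proof}
Choose a quasi-compact open $U\subset\Bun$ that contains the underlying bundles
of all $b$-stable Higgs bundles. By Lemma \ref{basis}, $Z$ agrees over $U$ with
a finite combination of Laumon cycles. Let $\widetilde Z$ be the same
combination in characteristic zero. Then $\widetilde Z_b$ specializes to $Z_b$
in a proper family, so its tautological integrals vanish. Theorem
\ref{generation} gives $\widetilde Z_b=0$, and hence $Z_b=0$.
\end{proof}

\begin{prop}\label{limit integrals}
If $(\Lambda_\alpha)_{b/p}=0$, then $(\sF\Lambda_\alpha)_b=0$. In general,
\[
\int_{(\sF\Lambda_\alpha)_b}\eta=\int_{(\Lambda_\alpha)_{b/p}}\psi\eta .
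\]
\end{prop}
\begin{proof}
Choose a lifting of Frobenius on an affine open set containing $D$. On this open
set the bundle underlying $C^{-1}(E,\theta)$ is functorially $F^*E$
\cite{OV,LSZ}, so flags in $E$ correspond to flags in $C^{-1}(E,\theta)$. The
equivalence $C^{-1}$ matches invariant subbundles, preserves their positions
relative to the flags, and multiplies their degrees by $p$. It therefore matches
$(b/p)$-stability with $b$-stability. The first assertion follows, since
stability is open.

Pull $\cZ_\alpha$ back to the stack of flagged $\lambda$-connections, and let
$\cZ$ be its stable part modulo scalars. It is flat over the $\lambda$-line. Its
fibre at $1$ is $C^{-1}\big((\Lambda_\alpha)_{b/p}\big)$, and the cycle of its
fibre at $0$ is $(\sF\Lambda_\alpha)_b$.

We claim that $\cZ$ is proper over the line. It suffices to test valuation rings
whose generic point maps to the dense open set $\lambda\neq0$. Such a point is
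$\lambda\cdot C^{-1}(E,\theta)$ for a point $(E,\theta)$ of the proper space
$(\Lambda_\alpha)_{b/p}$. Extend $(E,\theta)$ over the valuation ring, apply
$C^{-1}$, multiply the connection by $\lambda$, and use Proposition
\ref{Langton}. This proves the claim.

So $\eta$ has the same integral over the two fibres. The family
$C^{-1}(E,t\theta)$, $t\in\mathbb A^1$, shows that the universal
$C^{-1}(E,\theta)$ has the same Chern character as $F^*E$. Hence $C^{-1}$ pulls
$\eta$ back to $\psi\eta$, as in \cite{dCMSZ}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix a component $\Lambda_\beta$. By Lemma \ref{many flags}, choose $n$ and $b$
so that $(\Lambda_\beta)_b\neq0$. By Proposition \ref{limit integrals},
$m_{\beta\alpha}\neq0$ implies $(\Lambda_\alpha)_{b/p}\neq0$. This holds for
only finitely many $\alpha$, so the rows of $\sF$ are finite. By Lemma
\ref{detection}, there is an $\eta\in\sA^0$ such that $\int_{Z_b}\eta$ is the
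coefficient of $\Lambda_\beta$ in $Z$, for every cycle $Z$.

Since $b\in(0,1)^\Omega$, the pullback of $f_{\br,\be}$ to $\cB_{b,e}$ is the
sum of the $f_b^{\sigma,\be}$ over those $\sigma$ whose $a$th fibre meets each
$\Omega_\nu$ in $r_a$ labels. Lemma \ref{Eisenstein function} and specialization
give
\begin{equation}\label{sum over labels}
\int_{(\sE_{\br,e})_b}\eta=\epsilon(b,e)\sum_\sigma\Phi^\sigma_{b,e}(\eta).
\end{equation}
Proposition \ref{rational} now gives (1), because the series
$\sE^\beta_{\br,e}$ has integer coefficients.

For (2), take $e=pd$ and sum \eqref{comparison formula} over all $\tau$ with
ranks $\br$. By Proposition \ref{limit integrals} and \eqref{sum over labels}
for $X'$, the left side becomes $\epsilon(b/p,d)$ times the coefficient of
$\Lambda_\beta$ in $\sF\sE_{\br,d}(w^p)$. The right side becomes
\[
\epsilon(b,pd)\,p^{r(g-1)}\sum_{(r_{aj})}\sE^\beta_{(r_{aj}),pd}(\zeta^jw_a).
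\]
All the differences $b_i-b_j$ lie in $(-1,1)$, so
$\epsilon(b,pd)\epsilon(b/p,d)=(-1)^{(r-1)(p-1)d}$. This proves
\eqref{main formula}.

Finally, the coefficient of $\Lambda_\beta$ in $\sF Z$ depends only on the
restriction of $Z$ over a quasi-compact open substack of $\Bun$. By Lemma
\ref{basis}, that restriction is a finite combination of Laumon cycles. Their
images under $\sF$ are read off from \eqref{main formula}, which proves (3).
\hfill\qedsymbol

\subsection{Proofs of Theorem \ref{counts} and Corollary \ref{opers}}
The moduli space of stable $\lambda$-connections of degree $pd$ is
quasi-projective \cite{Langer}. It is smooth over the $\lambda$-line:
obstructions are detected by the trace, and they vanish in rank one because the
degree is divisible by $p$. The attracting set $\mathcal W$ of $P$ is an affine
space on which $\Gm$ acts with positive weights, and its fibre at $\lambda=1$ is
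$W_P$.

The symplectic form on the Higgs moduli space has weight one. Hence the fibre
$\mathcal W_0$ and the repelling set of the fixed component through $P$ are
smooth, have half the dimension, and meet transversally at $P$. The repelling
set consists of nilpotent Higgs bundles, so it is open in $\Lambda_\beta$. Since
$P$ is very stable, the intersection number of $\mathcal W_0$ with
$\sF(\Lambda_\alpha)$ is $m_{\beta\alpha}$.

The closed cone $\cZ_\alpha\cap\mathcal W$ meets $\lambda=0$ at most in $P$. By
the graded Nakayama lemma it is finite over the $\lambda$-line. Conservation of
number then shows that the intersection numbers at $\lambda=0$ and $\lambda=1$
agree. This proves Theorem \ref{counts}.

Now let $P$ have degree $0$ and an everywhere regular Higgs field. Regularity is
an open condition, so $P$ lies on a single component $\Lambda_{\reg}$. Its type
is $r_a=1$, $e_a=(2a-r-1)(g-1)$. A Higgs bundle with limit $P$ is in companion
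form, so it is determined by its characteristic polynomial. Hence $P$ is very
stable.

If $\theta$ is everywhere regular, a flag satisfying \eqref{lowering} has $r$
steps, and
$\operatorname{im}\theta^{r-a}\subset G_a\subset\ker\theta^a$ forces
$G_a=\ker\theta^a$. Thus $\Lambda_{\reg}$ occurs only in the Laumon cycle of its
own type. By \eqref{reldim}, its coefficient there is $(-1)^{\binom r2(g-1)}$.
Therefore $\sE^{\reg}_{\br,0}=0$ unless $\br=(1,\dots,1)$, and
\[
\sE^{\reg}_{(1,\dots,1),0}(z)=\prod_{a\neq a'}(1-z_a/z_{a'})^{1-g}.
\]
Taking the coefficient of $\Lambda_{\reg}$ in \eqref{main formula} gives
Corollary \ref{opers}.\hfill\qedsymbol

\subsection{Two Examples}
If $\Lambda_\alpha$ has no stable point, then neither does
$\sF(\Lambda_\alpha)$. We discard such components in both examples.

First, suppose $(r-1)(g-1)>r$, and let $\alpha$ have ranks $(r-1,1)$ and degrees
$(-1,1)$. By \eqref{reldim}, $Y_\alpha$ does not dominate $\Bun$. On the stable
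locus, the coefficient of $z_2/z_1$ in $\sE_{(r-1,1),0}$ is therefore
$(-1)^{r-(r-1)(g-1)}\Lambda_\alpha$. A general connection on
$C^{-1}(\Lambda_\alpha)$ has $p$-curvature of rank one with kernel of degree
$-p$. By Corollary \ref{opers}, the number of opers on this component is
\[
n_\alpha=(-1)^rp^{r(g-1)+1}\sum_{\substack{S\subset\mu_p(\C)\\ |S|=r-1}}\
\prod_{x\neq x'\in S}(1-x/x')^{1-g}\cdot[y^p]\prod_{x\in S}
\Big(\frac{y/x}{(1-y/x)^2}\Big)^{g-1},
\]
where $[y^p]$ denotes the coefficient of $y^p$.

Second, let $r=g=2$ and $d=0$. The components with stable points are the zero
section $\Lambda_0$ and $\Lambda_{\reg}$. The line subsheaves of degree $-1$ of a
general complex bundle form a smooth curve of genus $5$, and those of any smaller
degree form a projective bundle over the Jacobian. With $y=z_2/z_1$, this gives
$\sE_{(1,1),0}=-y(1-y)^{-2}(8\Lambda_0+\Lambda_{\reg})$. Theorem \ref{main}
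yields
\[
\sF(8\Lambda_0+\Lambda_{\reg})=p^5(8\Lambda_0+\Lambda_{\reg}),\qquad
\sF\Lambda_0=p^3\Lambda_0+\frac{p^5-p^3}{24}(8\Lambda_0+\Lambda_{\reg}).
\]
In the basis $(\Lambda_0,\Lambda_{\reg})$,
\[
\sF=p^2\begin{pmatrix}(p^3+2p)/3&16(p^3-p)/3\\ (p^3-p)/24&(2p^3+p)/3\end{pmatrix}.
\]
The factor $p^2$ comes from the Jacobian. The first column agrees with the known
degree of the Verschiebung \cite{LP,Osserman} and the known number of dormant
indigenous bundles \cite{Mochizuki}.

\end{document}
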